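\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mn}{\mathrm{M}_n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
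\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\rhob}{\bar{\rho}}
\newcommand{\ps}[1]{[\![#1]\!]}

\title{Characteristic cycles of mod $p$ Hecke eigenspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a $p$-adic field and $\pi$ be the representation of $\GL_n(F)$ on a mod $p$ Hecke eigenspace of a definite unitary group.
When the Taylor--Wiles method applies and the patched deformation ring is smooth, we prove that the characteristic cycle of $\pi$ over the Iwasawa algebra is a positive integer multiple of an explicit complete intersection: the zero fibre of a Hitchin map twisted by Frobenius.
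The components which support the principal series occur in this fibre with multiplicity $\prod_i\binom{n}{i}^{[F:\Qp]}$.
This is the dimension of the algebraic representation $L^\otimes$ which, according to Breuil and Herzig, should govern the structure of $\pi$.
It also follows that, except for $\GL_2(\Qp)$, finitely many extensions between subquotients of parabolically induced representations never suffice to build $\pi$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F/\Qp$ be a finite extension of degree $d$, $n\geq2$ be an integer and $\rhob$ be an $n$-dimensional mod $p$ representation of the absolute Galois group of $F$.
A globalisation of $\rhob$ cuts out of a space of mod $p$ automorphic forms an admissible smooth representation $\pi$ of $G=\GL_n(F)$, which is the candidate for a mod $p$ Langlands correspondence.
Breuil and Herzig (\cite{BH}, for $F=\Qp$), and then Breuil, Herzig, Hu, Morra and Schraen (\cite{BHHMS2}), predicted that up to multiplicity $\pi$ is modelled on the algebraic representation
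\begin{equation*}
L^\otimes=\bigotimes_{F\hookrightarrow\overline{\mathbb{Q}}_p}\ \bigotimes_{i=1}^{n-1}\textstyle\bigwedge^i(\mathrm{Std}),\qquad \displaystyle\dim L^\otimes=\prod_{i=1}^{n-1}\binom{n}{i}^{d}.
\end{equation*}
For $F=\Qp$ and $\rhob$ a generic sum of characters, the $n!$ extremal weights of $L^\otimes$ should correspond to principal series, and the other weights to constituents which involve supersingular representations.

This picture was a motivation for Hauseux's computation of the extensions between parabolically induced representations (\cite{Hau}), which Heyer carried further by means of a derived geometrical lemma (\cite{Hey}).
These results describe how the induced constituents of $\pi$ can fit together.
They leave open how much of $\pi$ such constituents account for, and whether the rest of $L^\otimes$ is present.
For $n=2$, $F$ unramified and $\rhob$ generic, the answer is known, and it rests on the graded module of the dual of $\pi$ over an Iwasawa algebra and on its characteristic cycle (\cite{BHHMS1,BHHMS2,BHHMS3}).
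Sorgdrager bounded the support of this cycle for $n=2$ and any $F$ (\cite{So1,So2}).
As noted in \cite{DLLM}, the detailed results of the unramified case have not been extended to ramified $F$ or to $n>2$.

\medskip

We compute the characteristic cycle of $\pi$ for all $n$ and $F$, up to one positive integer, and we find the dimension of $L^\otimes$ in it.

\subsection*{Presentation of the main results}

To describe the objects, assume first that $F$ is unramified and $p>2$.
Let $k$ be the coefficient field, $H=1+p\Mn(\Oc_F)$ and $\Lambda=k\ps{H}$.
The graded ring of $\Lambda$ for the powers of its maximal ideal is the ring of functions on the space $\Xc$ of families of $n\times n$ matrices $(x_j)_{j\in\Z/d}$.
The support of $\gr\pi^\vee$ is the \emph{characteristic variety} $\Char(\pi)\subseteq\Xc$, and the corresponding cycle is the \emph{characteristic cycle} $\CC(\pi)$.
Let $x'_j$ be the matrix obtained by raising the entries of $x_{j+1}$ to the power $p$.
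We define a closed subscheme $Y\subseteq\Xc$ by the polynomial identities
\begin{equation*}
\det\left(T+x_j+tx'_j\right)=T^n\qquad(j\in\Z/d).
\end{equation*}
For a general $F$ one uses a smaller group $H$ and a weighted filtration, and $x'_j=x_{j+1}$ for some of the indices (see §~\ref{ssec:dim} and §~\ref{ssec:fil}).
In all cases $Y$ is a complete intersection of dimension $dn(n-1)/2$.
It is neither irreducible nor reduced.

Assume $p\nmid2n$.
We let $M_\infty$ be a patched module attached to $\rhob$ in \cite{CEGGPS}, $R_\infty$ be the patched deformation ring and $\pi=(M_\infty/\mf_{R_\infty}M_\infty)^\vee$ be the corresponding Hecke eigenspace.

\begin{theo}[Theorem \ref{theo:global}] \label{intro:main}
Let $F$ and $n$ be arbitrary and assume $\Hom(\rhob,\rhob(1))=0$.
\begin{enumerate}
\item The characteristic variety of $\pi$ is the whole of $Y$.
\item If $R_\infty$ is formally smooth, then $\CC(\pi)=c\,[Y]$ for some integer $c\geq1$.
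\end{enumerate}
\end{theo}

One can arrange for $R_\infty$ to be formally smooth when, for example, $F$ is unramified and $\rhob$ is moreover Fontaine--Laffaille with distinct weights.
Note that $Y$ depends neither on $\rhob$ nor on the global choices.
The theorem is a mod $p$ counterpart of the principle that the characteristic cycle of a Hecke eigensheaf is the global nilpotent cone (\cite{Lau,BD}).

Let $\nf\subset\Xc$ be the subspace where all the $x_j$ are strictly upper triangular.
It is an irreducible component of $Y$.
We write $\mu$ for the coefficient of $[\nf]$ in a characteristic cycle.
This is an additive invariant.

\begin{theo}[Theorem \ref{theo:BH}]
Assume $F$ unramified and keep the hypotheses of Theorem \ref{intro:main} (2).
Then $\mu$ takes the value $1$ on every principal series, and
\begin{equation*}
\mu(\pi)=c\cdot\dim L^\otimes.
\end{equation*}
\end{theo}

For instance, $\mu(\pi)$ is a positive multiple of $9$ for $\GL_3(\Qp)$ and of $96$ for $\GL_4(\Qp)$, whether or not $\rhob$ is reducible.
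We also obtain the leading term of the Hilbert function of $\pi$.
The other components of $Y$ have the following consequence.

\begin{coro}[Corollary \ref{coro:ss}]
Assume $\Hom(\rhob,\rhob(1))=0$ and $G\neq\GL_2(\Qp)$.
Then $\pi$ has no finite filtration whose graded pieces are subquotients of admissible representations induced from proper parabolic subgroups.
\end{coro}

We do not compute $c$, which we expect to be the usual automorphic multiplicity.
Nor do we prove that $\pi$ has finite length, or identify $\mu(\pi)$ with the dimension of a Galois representation.
Thus our results give a numerical form of the predictions of \cite{BH,BHHMS2}, and not their conjectures themselves.

\subsection*{Strategy of proof and methods used}

The scheme $Y$ is the zero fibre of a map $\Phi:\Xc\to\Bc$ given by the coefficients of the characteristic polynomials of the pencils $x_j+tx'_j$.
We view such a pencil as a Higgs field on $\Pb^1$, which allows us to adapt arguments from the theory of the Hitchin map.
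We prove that $\Phi$ is flat and that its general fibre is integral, and we compute the multiplicity of $Y$ along $\nf$ by the method of Hausel and Hitchin (\cite{HH}).

By a theorem of Dospinescu, Pa\v{s}k\=unas and Schraen (\cite{DPS}), $M_\infty$ has an infinitesimal character.
Sorgdrager's idea is to take the symbols of the Casimir elements for radii of analyticity close to $1$.
In a preparatory step we carry this out for $\GL_n$.
It yields the inclusion $\Char(\pi)\subseteq Y$, and hence the flatness of $M_\infty$ by the criterion of Gee and Newton (\cite{GN}).

This step does not tell which components of $Y$ occur, nor with which multiplicities.
Our main point is that these can be found by deforming $\pi$ along a formal curve $\Spec k\ps{y}$ in the deformation space.
We give $y$ a variable weight $\kappa$ in the filtration and we set its symbol equal to $1$.
For large $\kappa$ this gives the cycle $\CC(\pi)$.
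As $\kappa$ decreases, the cycle stays constant until it moves, at a critical value, into a single non-zero fibre of $\Phi$.
Using the projectivity of $M_\infty$ and a curve selection result, we choose the curve so that this fibre is integral.
The cycle is then a multiple of the fibre, and the fibre degenerates to $[Y]$.

\subsection*{Notation and terminology}

We write $e$ for the ramification index of $F$, $\varpi_F$ for a uniformiser, $k_F$ for the residue field and $F_0$ for the maximal unramified subfield.
We put
\begin{equation*}
\delta\coloneqq dn(n-1)/2,\qquad\delta'\coloneqq dn(n+1)/2.
\end{equation*}
We let $B$ (resp. $B^-$) be the upper (resp. lower) triangular subgroup of $G$.

The coefficient field $E$ is a finite extension of $\Qp$ containing the Galois closure of $F$, or the completed maximal unramified extension of such a field.
We write $\Oc$, $\varpi$ and $k$ for its ring of integers, a uniformiser and its residue field, and $[\,\cdot\,]$ for Teichm\"uller lifts.
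We normalise $v_p(p)=1$.
We fix an embedding $\iota:F\to E$, with reduction $\tau:k_F\to k$.
Supports and cycles are taken over $\bar k$, and $(-)^\vee$ denotes the $k$-linear dual (continuous, for a profinite module).
The maximal ideal of a local ring $R$ is $\mf_R$.

For a matrix $x$, we write $c_i(x)$ for the sum of its principal $i\times i$ minors and $x^{(q)}$ for the matrix of the $q$-th powers of its entries.

\numberwithin{theo}{subsection}

\section{A twisted Hitchin map}

This section is purely geometric, and $k$ is algebraically closed throughout.
In §~\ref{ssec:dim}, we define $\Phi$ and show that it is flat.
In §~\ref{ssec:gen}, we study its general fibre.
In §~\ref{ssec:mult}, we find the multiplicity of $\nf$ in its zero fibre.

\subsection{Dimension of the fibres} \label{ssec:dim}

For $j\in\Z/d$, we put $q_j\coloneqq p$ if $j\equiv-1\bmod e$ and $q_j\coloneqq1$ otherwise.
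On $\Xc\coloneqq\Mn^{\Z/d}$ we set $x'_j\coloneqq x_{j+1}^{(q_j)}$, and we define polynomials $\Phi_{j,i,l}$ with coefficients in $\Fp$ by
\begin{equation*}
c_i\left(x_j+tx'_j\right)=\sum_{l=0}^i\Phi_{j,i,l}(x)\,t^l.
\end{equation*}

\begin{defi}
We let $\Phi:\Xc\to\Bc\coloneqq\Ab^{\delta'}$ be the map with coordinates $\Phi_{j,i,l}$ for $j\in\Z/d$ and $0\leq l<i\leq n$.
We let $Y$ be its scheme-theoretic fibre at $0$.
\end{defi}

Since $\Phi_{j,i,i}=\Phi_{j+1,i,0}^{q_j}$, the omitted coefficients vanish on $Y$ as well.
We let $\Gm$ act on each $x_j$ by a positive weight, to be specified in §~\ref{ssec:fil}.
The $\Phi_{j,i,l}$ are then homogeneous, so that $\Phi$ is equivariant for an action on $\Bc$ with positive weights.

The next lemma is a variant of the isotropy of the global nilpotent cone (cf. \cite{Gin}; see \cite{CM} for nilpotent pencils in characteristic $0$).
We write $o(x)$ for the rank of $\ad x$.

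\begin{lemm} \label{lemm:iso}
Let $K/k$ be a finitely generated field extension and $x,x'\in\Mn(K)$ be such that $x+tx'$ is nilpotent over $K(t)$.
Then
\begin{equation*}
\dim_K\left\{\partial x\mid\partial\in\Der_k(K),\ \partial x'=0\right\}\leq\tfrac12\left(o(x)-o(x')+n(n-1)\right).
\end{equation*}
\end{lemm}

\begin{proof}
The matrices $r_1=x$, $r_2=x'$ and $r_3=-x-x'$ are nilpotent.
Write $r_i=g_in_ig_i^{-1}$ with $g_i\in\GL_n(K)$ and $n_i\in\Mn(k)$ strictly upper triangular, and put $\lambda_i\coloneqq\tr(n_ig_i^{-1}dg_i)\in\Omega^1_{K/k}$.
We first prove that $\lambda_1+\lambda_2+\lambda_3=0$.

Let $\partial\in\Der_k(K)$, extended to $K(t)$ by $\partial t=0$.
It preserves every local ring of $\Pb^1_K$.
The matrix $\varphi=x/t+x'/(t-1)$ is nilpotent, so there is $\gamma\in\GL_n(K(t))$ with $\gamma^{-1}\varphi\gamma$ strictly upper triangular.
The form $\tr(\varphi\,\partial\gamma\,\gamma^{-1})\,dt$ is unchanged when $\gamma$ is multiplied on the right by an upper triangular matrix.
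By such a change we can make $\gamma$ regular and invertible at any given closed point.
Thus the only poles of this form are $0,1,\infty$, with residues $\tr(r_i\,\partial\gamma_i\,\gamma_i^{-1})$, where $\gamma_i\in\GL_n(K)$ and $\gamma_i^{-1}r_i\gamma_i$ is strictly upper triangular.
Writing $\gamma_i=g_ih$, this residue is $\lambda_i(\partial)+\tr(n_i\,\partial h\,h^{-1})$.
A Bruhat decomposition $h=\beta w\beta'$ gives
\begin{equation*}
\tr\left(n_i\,\partial h\,h^{-1}\right)=\tr\left(n_i\,\partial\beta\,\beta^{-1}\right)+\tr\left(h^{-1}n_ih\,\beta'^{-1}\partial\beta'\right)=0,
\end{equation*}
because $n_i$ and $h^{-1}n_ih$ are strictly upper triangular.
The claim now follows from the residue theorem.

The space $V_i=[\Mn(K),r_i]$ has dimension $o(r_i)$ and carries the symplectic form $([a,r_i],[a',r_i])\mapsto\tr(r_i[a,a'])$.
If $a_i=\partial g_i\,g_i^{-1}$ and $a'_i=\partial'g_i\,g_i^{-1}$, then $\partial r_i=[a_i,r_i]$ and $d\lambda_i(\partial,\partial')=-\tr(r_i[a_i,a'_i])$.
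Hence the vectors $(\partial r_i)_i$ form an isotropic subspace of $V_1\oplus V_2\oplus V_3$.
A vector $([a,r_i])_i$ with $a\in\Mn(K)$ is orthogonal to every vector whose three components have sum zero.
So the vectors of these two kinds together span an isotropic subspace, of dimension at most $\frac12\sum_io(r_i)$.
It surjects onto $V_2$, and the kernel contains $(\partial x,0,-\partial x)$ whenever $\partial x'=0$.
We conclude since $o(r_3)\leq n(n-1)$.
\end{proof}

\begin{prop} \label{prop:dim}
The coordinates of $\Phi$ form a regular sequence.
In particular $\Phi$ is flat and its fibres have pure dimension $\delta$.
\end{prop}

\begin{proof}
By homogeneity it is enough to show $\dim Y\leq\delta$.
Let $K$ be the function field of a reduced irreducible component of $Y$, whose dimension is that of $\Der_k(K)$.
For $0\leq j\leq d$, let $D_j$ be the space of derivations killing $x_j,\dots,x_{d-1}$.
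Thus $D_0=0$ and $D_d=\Der_k(K)$.
Every element of $D_{j+1}$ kills $x'_j$ (for $j=d-1$ because $q_{d-1}=p$).
By Lemma \ref{lemm:iso},
\begin{equation*}
\dim D_{j+1}/D_j\leq\tfrac12\left(o(x_j)-o(x_{j+1})+n(n-1)\right).
\end{equation*}
The sum of the right-hand sides is $\delta$.
\end{proof}

\subsection{The general fibre} \label{ssec:gen}

\begin{lemm} \label{lemm:smooth}
The map $\Phi$ is smooth outside a closed subset of codimension at least $2$.
\end{lemm}

\begin{proof}
Recall that a matrix is regular if its centraliser has dimension $n$, and that the other matrices form a closed subset of codimension $3$.
For each $(t_0:t_1)\in\Pb^1$, the map $x\mapsto t_0x_j+t_1x'_j$ is a surjective homomorphism of algebraic groups $\Xc\to\Mn$.
So outside a closed subset of codimension at least $2$, all the members of all the pencils are regular.
We show that $\Phi$ is smooth at such a point $x$.

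Since $dx'_{d-1}=0$, the Jacobian matrix is block triangular for the order $0,\dots,d-1$ of the indices $j$.
With $\varphi=t_0x_j+t_1x'_j$, the $j$-th diagonal block is the map induced on global sections by the morphism of vector bundles on $\Pb^1$
\begin{equation*}
\Mn\otimes\Oc_{\Pb^1}\to\bigoplus_{i=1}^n\Oc_{\Pb^1}(i-1),\qquad v\mapsto\left((dc_i)_\varphi(v)\right)_i.
\end{equation*}
We have $(dc_i)_\varphi(v)=\sum_{a<i}(-1)^ac_{i-1-a}(\varphi)\tr(\varphi^av)$.
As $\varphi$ is everywhere regular, this morphism is surjective and its kernel is the orthogonal of the centraliser of $\varphi$.
The kernel is therefore the image of $\ad\varphi:\Mn\otimes\Oc_{\Pb^1}(-1)\to\Mn\otimes\Oc_{\Pb^1}$, so its $\mathrm H^1$ vanishes.
Hence the block is surjective.
\end{proof}

The following argument adapts \cite[Theorem 1.1]{PPY} to characteristic $p$.

\begin{prop} \label{prop:gen}
There is a non-zero homogeneous polynomial $\Delta$ of positive degree on $\Bc$ such that $\Phi^{-1}(a)$ is integral whenever $\Delta(a)\neq0$.
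\end{prop}

\begin{proof}
The set of points with geometrically integral fibre is constructible and $\Gm$-stable, so it suffices to treat the generic point.
The extension $k(\Xc)/k(\Bc)$ is separable by Lemma \ref{lemm:smooth}.
It remains to prove that the algebraic closure $K$ of $k(\Bc)$ in $k(\Xc)$ is $k(\Bc)$.
Since $k[\Xc]$ is normal, $K$ is the fraction field of the graded ring $K\cap k[\Xc]$.
We show by induction on the degree that a homogeneous $f\in K\cap k[\Xc]$ of positive degree lies in $k[\Bc]$.

Write $(\Phi_\nu)$ for the coordinates of $\Phi$.
As $K/k(\Bc)$ is finite separable, they form a $p$-basis of $K$, and $df=\sum_\nu\partial_\nu f\,d\Phi_\nu$ with $\partial_\nu f\in K$.
By Lemma \ref{lemm:smooth}, the $\partial_\nu f$ are regular outside codimension $2$, so they are polynomials.
They are homogeneous of smaller degree, hence in $k[\Bc]$.
Write $f=\sum_\alpha h_\alpha^p\Phi^\alpha$ with $h_\alpha\in K$ and $0\leq\alpha_\nu<p$.
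By uniqueness of such expansions, the $h_\alpha$ are homogeneous, and $h_\alpha\in k[\Bc]$ for $\alpha\neq0$ (expand $\partial_\nu f$ for some $\nu$ with $\alpha_\nu\neq0$).
Then $h_0^p$ is a polynomial, and so is $h_0$.
Its degree is smaller than that of $f$, so $h_0\in k[\Bc]$.
\end{proof}

\subsection{Multiplicity of the triangular component} \label{ssec:mult}

The subspace $\nf\subset\Xc$ of families of strictly upper triangular matrices lies in $Y$ and has dimension $\delta$, so it is an irreducible component.
The two results below are the analogues of the criterion for very stability and of the multiplicity formula of \cite{HH}.

\begin{lemm} \label{lemm:stable}
Let $u,u'$ be $n\times n$ matrices over an algebraically closed field, supported on the superdiagonal, with entries $u_\alpha,u'_\alpha$ in position $(\alpha,\alpha+1)$.
Assume that the $u'_\alpha$ are non-zero and that the ratios $u_\alpha/u'_\alpha$ are distinct.
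If $\beta$ is lower triangular and $u+\beta+tu'$ is nilpotent for all $t$, then $\beta=0$.
\end{lemm}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear.
Put $\varphi=t_0(u+\beta)+t_1u'$ and let $v$ be the last vector of the standard basis.
Then
\begin{equation*}
\det\left(v,\varphi v,\dots,\varphi^{n-1}v\right)=\pm\prod_{\alpha=1}^{n-1}\left(t_0u_\alpha+t_1u'_\alpha\right)^\alpha,
\end{equation*}
and this has no zero of order $\geq n$ on $\Pb^1$.
Generically $\varphi$ is regular nilpotent.
Let $\ell$ be a row of coprime homogeneous polynomials of the same degree with $\ell\varphi=0$.
Near any point of $\Pb^1$, choose a basis adapted to the kernels of the powers of $\varphi$ at the generic point.
In this basis $\varphi$ is strictly upper triangular and $\ell$ is a unit times the last coordinate.
Hence $(\ell v)^n$ divides the determinant above.
So $\ell v$ has no zero, and $\ell$ is constant.
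Taking $t_0=0$ gives $\ell u'=0$, so that $\ell$ is proportional to $(0,\dots,0,1)$.
Thus the last row of $\beta$ is zero, and the induction hypothesis applies to the upper left block of size $n-1$.
\end{proof}

\begin{prop} \label{prop:mult}
The multiplicity of $Y$ along $\nf$ is $\dim L^\otimes$.
\end{prop}

\begin{proof}
Let $K$ be the function field of $\nf$.
Write $\beta_j$ for the lower triangular part of $x_j$ (diagonal included), and $u_j,u'_j$ for the superdiagonal parts of $x_j,x'_j$.
The multiplicity is the length of the quotient of $K\ps{\beta}$, a power series ring in $\delta'$ variables, by the $\delta'$ coordinates of $\Phi$.

Give the entry $(\alpha,\gamma)$ of $\beta_j$ the weight $\alpha-\gamma+1$.
In each term of a principal $i\times i$ minor, the integers $\alpha-\gamma+1$ have sum $i$.
They vanish on the superdiagonal and are negative above it.
Hence $\Phi_{j,i,l}$ has order at least $i$, and its part of weight $i$ is the coefficient of $t^l$ in
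\begin{equation*}
c_i\left(u_j+\beta_j+t(u'_j+\beta'_j)\right),
\end{equation*}
where $\beta'_j=\beta_{j+1}$ if $q_j=1$ and $\beta'_j=0$ if $q_j=p$.
Consider a common zero of these forms over $\bar K$.
If $\beta'_j=0$, the coefficient of $t^i$ vanishes too, and Lemma \ref{lemm:stable} gives $\beta_j=0$.
Starting from $j=d-1$, we find that all the $\beta_j$ are zero.

So these forms are a regular sequence, and the length is the product of their weights divided by the product of the weights of the variables.
For each $j$ there are $i$ equations and $n+1-i$ variables of weight $i$.
The length is therefore the $d$-th power of $\prod_{i=1}^ni^{2i-n-1}=\prod_{i=1}^{n-1}\binom ni$.
\end{proof}

\section{Filtrations of Iwasawa modules}

This section contains the non-commutative algebra that we need.
In §~\ref{ssec:fil}, we introduce weighted filtrations and characteristic cycles.
In §~\ref{ssec:var}, we describe how a graded module depends on the weights.
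In §~\ref{ssec:curve}, we prove a curve selection result for characteristic varieties.

\subsection{Definition of filtrations} \label{ssec:fil}

We fix a strictly increasing and strictly convex sequence of positive integers $(w_j)_{j\geq0}$ such that $w_{j+e}=pw_j$.
If $e=1$ we take $w_j=p^j$.
In general one can take $w_a=\lfloor Cp^{a/e}\rfloor$ for $0\leq a<e$, with $C$ large.
We put $H\coloneqq1+p^m\Mn(\Oc_F)$, where $m=1$ if $e=1$ and $p>2$, and $m=2$ otherwise.
Then $H$ is a uniform pro-$p$ group and $p^mw_0>2w_{e-1}$.

Let $(\omega_u)$ be a $\Z_p$-basis of $\Oc_{F_0}$ and $(\omega_u^*)$ be the dual basis for the trace form.
For $0\leq a<e$ and an elementary matrix $E_{\alpha\gamma}$, we put
\begin{equation*}
b_{u,a}^{\alpha\gamma}\coloneqq\exp\left(p^m\omega_u\varpi_F^aE_{\alpha\gamma}\right)-1\in\Oc\ps{H}.
\end{equation*}
Let $R=\Oc\ps{y_1,\dots,y_h}$ with $h\geq0$, $A\coloneqq R\ps{H}$ and $\bar A\coloneqq A/\varpi$.
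We call $\varpi$, the $y_i$ and the $b_{u,a}^{\alpha\gamma}$ the \emph{variables}, and we order them.
Every element of $A$ is uniquely a series in the ordered monomials with Teichm\"uller coefficients.

Given real numbers $\kappa>0$ and $0<s\leq1/(2w_e)$, we give $\varpi$, $y_i$ and $b_{u,a}^{\alpha\gamma}$ the weights $v_p(\varpi)$, $\kappa$ and $sw_a$.
We let $\Fil^\nu A$ be the closed $\Oc$-span of the products of variables of total weight at least $\nu$.
We write $\sigma$ for the principal symbol and put $\epsilon\coloneqq\sigma(\varpi)$.
We keep the name $y_i$ for $\sigma(y_i)$.

\begin{lemm}
The ring $\gr A$ is the polynomial ring over $k$ in the symbols of the variables.
\end{lemm}

\begin{proof}
A commutator in $H$ is of the form $g^{p^m}$, and $g^{p^m}-1\equiv(g-1)^{p^m}$ modulo $p(g-1)$.
So the commutator of two variables has weight at least $\min(p^msw_0,1+sw_0)>2sw_{e-1}$.
Thus $\gr A$ is a quotient of the polynomial ring.
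Our filtration and the $\mf_A$-adic one agree up to a bounded factor in the index, so their Hilbert functions have the same order of growth.
This excludes a proper quotient.
\end{proof}

Thus the symbol of a series is the sum of its terms of least weight.
On $\bar A$ only the ratio $\kappa/s$ matters.
There we take $s=1$ and write $\gr_\kappa$.
On $\Lambda\coloneqq k\ps{H}$ we obtain a single filtration, indexed by the integers, which is the $\mf_\Lambda$-adic one if $e=1$.

For an integer $j\geq0$, let $a$ be its remainder modulo $e$ and $q=p^{\lfloor j/e\rfloor}$.
We put
\begin{equation} \label{coord}
(x_j)_{\alpha\gamma}\coloneqq\sum_u\tau(\omega_u^*)^{1/q}\,\sigma\left(b_{u,a}^{\alpha\gamma}\right).
\end{equation}
This depends only on $j$ modulo $d$, and it is an invertible change of variables by the independence of the embeddings $k_F\to k$.
We thereby identify $\gr\Lambda$ with $k[\Xc]$, where $x_j$ has weight $w_a$.

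A finitely generated module $M$ over $A$, $\bar A$ or $\Lambda$ is given the filtration $\Fil^\nu A\cdot M$, which is complete and separated.
If $M$ is a $\Lambda$-module, we let $\Char(M)\subseteq\Xc$ be the support of $\gr M$.
Its dimension is the Gelfand--Kirillov dimension of $M$.
If this is at most $\delta$, we let $\CC(M)$ be the $\delta$-dimensional cycle of $\gr M$.
For an admissible representation we apply these definitions to its dual.

We use the standard theory of good filtrations (cf. \cite{LvO}).
A $\Lambda$-module with a complete separated filtration whose graded module is finitely generated is itself finitely generated, and this graded module also computes $\Char$ and $\CC$.
In a short exact sequence, $\Char$ of the middle term is the union of the other two, and $\CC$ is additive.

\subsection{Variation of the weights} \label{ssec:var}

We adapt some arguments familiar from Gr\"obner fans.
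Write $M=A^r/N$.
A set $\Sf$ of monomials of $A^r$ is a \emph{topological basis} of $M$ if every element of $M$ is uniquely of the form $\sum_{\beta\in\Sf}[c_\beta]\beta$ with $c_\beta\in k$.
This notion does not involve the weights.
The same definition and the next lemma apply to $\bar A$ and $\Lambda$.

\begin{lemm} \label{lemm:basis}
A set of monomials which gives a basis of $\gr M$ is a topological basis of $M$.
If $N'\subseteq\gr N$ is a submodule such that $(\gr A)^r/N'$ is spanned by a topological basis $\Sf$ of $M$, then $N'=\gr N$.
\end{lemm}

\begin{proof}
The first assertion follows by successive approximation.
For the second, some subset of $\Sf$ gives a basis of $\gr M$.
This subset is a topological basis, so it equals $\Sf$.
Hence the surjection $(\gr A)^r/N'\to\gr M$ is injective.
\end{proof}

The following lemma sharpens the torsion-freeness results of \cite{ST,So1}.

\begin{lemm} \label{lemm:tf}
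Assume that $M$ has no $\varpi$-torsion, and write $M/\varpi=\bar A^r/\bar N$.
If $\gr\bar N$ is generated in weights less than that of $\varpi$, then $\gr M=\gr(M/\varpi)[\epsilon]$.
The same holds for a module over $k\ps{y}\ps{H}$, with $y$ in place of $\varpi$.
\end{lemm}

\begin{proof}
Choose elements of $\bar N$ of weight less than that of $\varpi$ whose symbols generate $\gr\bar N$.
Their lifts to $N$ have the same symbols, so $(\gr\bar N)[\epsilon]\subseteq\gr N$.
If $\Sf$ is a monomial basis of $\gr(M/\varpi)$, then $\{\varpi^i\beta\mid i\geq0,\beta\in\Sf\}$ is a topological basis of $M$, because $M$ is torsion-free.
We apply Lemma \ref{lemm:basis}.
The proof for $y$ is identical.
\end{proof}

For $f\in(\gr_\kappa\bar A)^r$ homogeneous, let $\ini_+f$ (resp. $\ini_-f$) be its part of lowest (resp. highest) total degree in the $y_i$.
For a graded submodule, $\ini_\pm$ denotes the span of these parts.

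\begin{lemm} \label{lemm:var}
Let $\bar M=\bar A^r/\bar N$.
\begin{enumerate}
\item There is a finite subset of $\bar N$ whose symbols generate $\gr_\kappa\bar N$ for all large $\kappa$.
\item Let $\kappa>0$.
For all small $\eta>0$, we have $\gr_{\kappa\pm\eta}\bar N=\ini_\pm\gr_\kappa\bar N$.
\end{enumerate}
\end{lemm}

\begin{proof}
We prove (1).
For $g\in\bar N$, take the part of $g$ of lowest degree in the $y_i$ and then its part of least weight in the other variables.
The result $\ini g$ is the symbol of $g$ for all large $\kappa$.
Finitely many of the $\ini g$ generate the module $N'$ which they span.
In each degree $i$ in the $y$'s, the quotient by $N'$ is the graded module of the $\Lambda$-module $(y)^i\bar M/(y)^{i+1}\bar M$.
So a monomial basis of this quotient is a topological basis of $\bar M$, and Lemma \ref{lemm:basis} gives $N'=\gr_\kappa\bar N$ for large $\kappa$.

We prove (2).
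For a given $g\in\bar N$ and $\eta$ small, the symbol of $g$ for $\kappa\pm\eta$ is $\ini_\pm$ of its symbol for $\kappa$.
By finite generation, $\ini_\pm\gr_\kappa\bar N\subseteq\gr_{\kappa\pm\eta}\bar N$ for small $\eta$.
A monomial basis of the quotient by $\ini_\pm\gr_\kappa\bar N$ is also a basis of $\gr_\kappa\bar M$, by linear algebra in each weight.
We apply Lemma \ref{lemm:basis} again.
\end{proof}

\subsection{Selection of a curve} \label{ssec:curve}

Here $k$ is algebraically closed.
We recall algebraic microlocalisation (cf. \cite{AVV}).
For a multiplicative set $T$ of non-zero homogeneous elements of $\gr\Lambda$, there is a complete filtered Noetherian ring $Q_T$, flat over $\Lambda$, such that $\gr(Q_T\otimes_\Lambda\Omega)=T^{-1}\gr\Omega$ for every finitely generated $\Lambda$-module $\Omega$.
Finitely generated $Q_T$-modules are complete and separated for their good filtrations.
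Our use of lattices below is inspired by the proof of Quillen's lemma in \cite{AW}.

\begin{prop} \label{prop:curve}
Let $C$ be a complete Noetherian local $k$-algebra with residue field $k$, and $\Omega$ be a $C\ps{H}$-module which is finitely generated over $\Lambda$.
Let $D\subset\Xc$ be a hypersurface defined by a homogeneous polynomial.
Assume $\Char(\Omega)\not\subseteq D$ and $\Char(\Omega/\mf_C\Omega)\subseteq D$.
Then there is a finite homomorphism $C\to k\ps{y}$ such that $\Char(\Omega\otimes_Ck\ps{y})\not\subseteq D$.
\end{prop}

\begin{proof}
Let $\pf$ be maximal among the ideals such that $\Char(\Omega/\pf\Omega)\not\subseteq D$.
We replace $C$ and $\Omega$ by $C/\pf$ and $\Omega/\pf\Omega$, so that
\begin{equation} \label{minimal}
\Char(\Omega/f\Omega)\subseteq D\quad\text{for all non-zero }f\in C.
\end{equation}
If $fg=0$, then $f\Omega$ is a quotient of $\Omega/g\Omega$.
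Thus $C$ is a domain, and by hypothesis it is not a field.
It is enough to prove $\dim C=1$.
Indeed, the normalisation of $C$ is then $k\ps{y}$.
Multiplication on $\Omega$ by a non-zero element of the conductor factors through $\Omega\otimes_Ck\ps{y}$, and we conclude by \eqref{minimal}.

Let $Z\not\subseteq D$ be an irreducible component of $\Char(\Omega)$.
Let $Q$ be the microlocalisation at the homogeneous elements which do not vanish identically on $Z$, and $L\coloneqq Q\otimes_\Lambda\Omega$.
The graded module $\gr L$ is non-zero and has finite length.
So $L$ has finite length over $Q$, and each $\gr^\nu L$ has finite length over $\Fil^0Q$.
By \eqref{minimal}, the non-zero elements of $C$ act surjectively, hence bijectively, on $L$.
Thus the fraction field $\Kc$ of $C$ acts on $L$.

\emph{First, we attach a valuation of $\Kc$ to each composition factor $L'$ of the $Q\otimes_k\Kc$-module $L$.}
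A lattice in $L'$ is a $\Fil^0Q$-submodule lying between two steps of the filtration.
Two lattices have a relative length $[U:U']\in\Z$, and $v(f)\coloneqq[U:fU]$ defines a homomorphism $\Kc^\times\to\Z$ independent of $U$.
We claim that $f$ stabilises a lattice if and only if $v(f)\geq0$.

The condition is clearly necessary.
The vectors $\xi$ for which $(f^i\xi)_{i\geq0}$ is bounded form a $Q\otimes_k\Kc$-submodule.
If it is $L'$, then the $f^i$ are uniformly bounded, since $L'$ is finitely generated over $Q$, and $f$ stabilises a lattice.
Otherwise it is zero.
In that case let $U=\Fil^0L'$, and let $z\in Q$ be a lift of the equation of $D$.
It is a unit, and the $z^aU$ for $a\in\Z$ are steps of the filtration.
We put $\ord\xi\coloneqq\max\{a\mid\xi\in z^aU\}$.
We have $\bigcap_{i\geq0}f^{-i}U=0$, and $U$ is the limit of the modules of finite length $U/z^aU$.
By the Mittag-Leffler property, $\bigcap_{i=0}^{i_0}f^{-i}U\subseteq zU$ for some $i_0\geq1$.
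This means that
\begin{equation*}
\ord\xi>\min_{1\leq i\leq i_0}\ord(f^i\xi)\quad\text{for all }\xi\neq0.
\end{equation*}
Applying this to the vectors $f^{-j}\xi$, we obtain $f^{-j}U\subseteq zU$ for large $j$.
So $v(f)<0$, which proves the claim.

Two commuting operators which each stabilise a lattice stabilise a common one.
Hence $v$ is a valuation, and it is trivial on $k$.
It is non-negative on $C$, which preserves the filtration.
It is positive on $\mf_C$, because a power of $\mf_C$ maps $\Omega$ into $\mf_\Lambda\Omega$.
If the residue field of $v$ is $k$, completion gives a local injection $C\to k\ps{y}$.
This is finite because $C$ is complete and not a field, so $\dim C=1$ as required.

\emph{Second, we show that the residue field of $v$ cannot be larger than $k$.}
Otherwise, let $g\in\Kc$ be a unit for $v$ with residue outside $k$.
Thus $v(g-\lambda)=0$ for all $\lambda\in k$.
Replacing $g$ by $(g-\lambda_0)^{-1}$ for a general $\lambda_0\in k$, we may assume that $g$ has non-negative valuation for every composition factor of $L$.
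Then $g$ stabilises a lattice in $L$: in an extension, lift a stable lattice of the quotient and add a large stable lattice of the submodule.
So the filtrations $\sum_{i=0}^{j}g^i\Fil^\bullet L$ do not depend on $j$ for $j$ large.
Fix such a $j$.

Write $g=f_1/f_2$ with $f_1,f_2\in C$, and put $\Omega_j\coloneqq(f_1,f_2)^j\Omega$.
By the choice of $j$, the map $\gr f_2:\gr\Omega_j\to\gr\Omega_{j+1}$ is bijective at the generic point of $Z$.
Choose an open set $V\subseteq\Xc\setminus D$ meeting $Z$, defined by inverting a homogeneous polynomial, over which this map is bijective and $Z$ is the only associated component of $\gr\Omega_j$.
Then $\bar g\coloneqq(\gr f_2)^{-1}\gr f_1$ is an endomorphism of $W\coloneqq(\gr\Omega_j)_{|V}$.

Since $W$ embeds in its generic stalk, which has finite length, $\bar g-\lambda$ is injective for almost all $\lambda\in k$.
On the other hand it fails to be surjective for infinitely many $\lambda$.
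Indeed, these $\lambda$ are the values of $\bar g$ on the support of $W$ as a $k[V][\bar g]$-module.
If they were finite in number, a product of factors $\bar g-\lambda$ would kill $W$.
The corresponding product of factors $g-\lambda$ would be topologically nilpotent on $L$, although its valuation $v$ is zero.

Choose $\lambda$ such that $\bar g-\lambda$ is injective and not surjective, and put $f\coloneqq f_1-\lambda f_2\neq0$.
After microlocalisation over $V$, the map $f:\Omega_j\to\Omega_{j+1}$ is strict and not surjective.
So $\Char(\Omega_{j+1}/f\Omega_j)$ meets $V$.
But this module is a subquotient of $\Omega/ff_2^j\Omega$, which contradicts \eqref{minimal}.
\end{proof}

\section{Families with an infinitesimal character}

We now prove the local form of the main theorem.
In §~\ref{ssec:cas}, we relate the centre of the enveloping algebra to $\Phi$.
In §~\ref{ssec:supp}, we deduce that the relevant supports lie in fibres of $\Phi$.
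In §~\ref{ssec:cycle}, we determine the cycle.

\subsection{Symbols of the Casimir elements} \label{ssec:cas}

Let $A_{\kappa,s}$ be the completion of $A[1/p]$ for the filtration of §~\ref{ssec:fil}.
Its graded ring is $(\gr A)[\epsilon^{-1}]$.
It receives the ring $R^{\mathrm{rig}}$ of analytic functions on the open unit polydisc, and the distribution algebra $D(H,E)$ (cf. \cite[§~4]{ST}).
The latter contains the enveloping algebra of $\gf\coloneqq E\otimes_{\Qp}\Lie G$, an element $X\in p^m\Mn(\Oc_F)$ being the logarithm of the group element $\exp X$.
We write $\mathrm Z(\gf)$ for the centre of this enveloping algebra.

\begin{defi}
A finitely generated $A$-module $M$ \emph{has an infinitesimal character} if there is a homomorphism $\chi:\mathrm Z(\gf)\to R^{\mathrm{rig}}$ such that $z-\chi(z)$ kills $A_{\kappa,s}\otimes_AM$ for all $z\in\mathrm Z(\gf)$ and all $\kappa,s$.
\end{defi}

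As $z-\chi(z)$ is central, this property is preserved by extension of $\Oc$ and by base change along a map $R\to\Oc\ps{y}$ which sends the $y_i$ into $y\Oc\ps{y}$.
It implies that
\begin{equation} \label{kill}
\sigma(z-\chi(z))\quad\text{kills}\quad(\gr M)[\epsilon^{-1}].
\end{equation}
Indeed, write $M=A^r/N$.
The product of $z-\chi(z)$ with a basis vector of $A^r$ lies in $A_{\kappa,s}N$, so it has the same symbol as a nearby element of $N[1/p]$.

Let $(E^\iota_{\alpha\gamma})$ be the standard basis of the factor $\mathfrak{gl}_n(E)$ of $\gf$ corresponding to $\iota$.
For $1\leq i\leq n$, let $z_i\in\mathrm Z(\gf)$ be the symmetrisation of the polynomial $c_i$ in the $E^\iota_{\alpha\gamma}$.
The next computation follows the one made for $n=2$ in \cite{So1}, with different weights.

\begin{lemm} \label{lemm:cas}
Put $s_j\coloneqq1/(e(w_{j+1}-w_j))$, which tends to $0$.
Let $j$ be large, $s=s_j$ and $q=p^{\lfloor j/e\rfloor}$.
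There are $\zeta,\theta\in k^\times\epsilon^\Z$ with $\theta\notin k$ such that
\begin{equation*}
\sigma(z_i)=\zeta^i\sum_{l=0}^i\theta^l\,\Phi_{j,i,l}^q\qquad(1\leq i\leq n).
\end{equation*}
Moreover, the weight of $z_i$ tends to $-\infty$ with $j$.
\end{lemm}

\begin{proof}
The idempotent of $E\otimes_{\Qp}F$ corresponding to $\iota$ is $\sum\iota(\lambda^*)\otimes\lambda$, where $\lambda$ runs over a basis of $F$ and $\lambda^*$ over the dual basis.
Let $f$ be the Eisenstein polynomial of $\varpi_F$ over $F_0$.
The basis dual to $(\varpi_F^a)$ is formed by the coefficients of $f(T)/(f'(\varpi_F)(T-\varpi_F))$.
Its $a$-th term lies in $f'(\varpi_F)^{-1}\varpi_F^{e-1-a}(1+\varpi_F\Oc_F)$.
So, up to a non-zero scalar independent of $(\alpha,\gamma)$,
\begin{equation*}
E^\iota_{\alpha\gamma}=\sum_{u,a}\iota\left(\omega_u^*\,\varpi_F^{-a}\,\eta_a\right)\log\left(1+b_{u,a}^{\alpha\gamma}\right)\quad\text{with }\eta_a\in1+\varpi_F\Oc_F.
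\end{equation*}
In the series $\log(1+b)$, a term whose exponent is not a power of $p$ has larger weight than the term whose exponent is its $p$-part.
The terms with index $a$ and exponent $p^\nu$ have weight $sw_{j'}-j'/e$, where $j'=a+\nu e$.
This is a strictly convex function of $j'$, and for $s=s_j$ it is minimal exactly at $j$ and $j+1$.
By \eqref{coord}, the matrix of the symbols of the $E^\iota_{\alpha\gamma}$ is therefore
\begin{equation*}
\zeta\left(x_j^{(q)}+\theta\,(x'_j)^{(q)}\right),
\end{equation*}
where $\theta$ is the symbol of a scalar of valuation $-1/e$.
Their common weight tends to $-\infty$, because $s_jw_j$ is bounded.
So for large $j$ the terms of $z_i$ of degree less than $i$ do not contribute to $\sigma(z_i)$, and we obtain $c_i$ of this matrix.
\end{proof}

\subsection{Computations on the supports} \label{ssec:supp}

In this subsection, $M$ is a finitely generated $A$-module without $\varpi$-torsion and with an infinitesimal character.
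We put $\bar M\coloneqq M/\varpi=\bar A^r/\bar N$.

\begin{prop} \label{prop:incl}
We have $\Char(M/\mf_RM)\subseteq Y$.
\end{prop}

\begin{proof}
By Lemma \ref{lemm:var} (1), there is a constant $C$ such that $\gr\bar N$ is generated in weights at most $C\kappa$ for the weights $(\kappa,s)$, as soon as $\kappa/s$ is large.
Fix $\kappa$ with $C\kappa<v_p(\varpi)$ and take $s=s_j$ with $j$ large.
Then $\gr M=(\gr\bar M)[\epsilon]$ by Lemma \ref{lemm:tf}.
The weight of $\chi(z_i)$ does not depend on $j$, so $\sigma(z_i-\chi(z_i))=\sigma(z_i)$.
By \eqref{kill} and Lemma \ref{lemm:cas}, and separating the powers of $\epsilon$, each $\Phi_{j,i,l}^q$ kills $\gr\bar M$.
Hence it kills the quotient $\gr(M/\mf_RM)$.
We can take $j$ in any class modulo $d$.
\end{proof}

When $R=\Oc\ps{y}$, we define for $\kappa>0$ a finitely generated $k[\Xc]$-module
\begin{equation*}
W_\kappa\coloneqq(\gr_\kappa\bar M)/(y-1).
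\end{equation*}

\begin{prop} \label{prop:fibre}
Assume $R=\Oc\ps{y}$.
For every $\kappa>0$, the map $\Phi$ is constant on the support of $W_\kappa$.
\end{prop}

\begin{proof}
We use the weights $(s_j\kappa,s_j)$ on $A$.
For large $j$, Lemma \ref{lemm:tf} gives $\gr M=(\gr_\kappa\bar M)[\epsilon]$.
By \eqref{kill}, the symbol of $z_i-\chi(z_i)$ becomes zero in $\bar k[\epsilon^{\pm1}]$ when evaluated at $y=1$ and at a point $x$ of the support of $W_\kappa$.
This symbol is one of
\begin{equation*}
\sigma(z_i),\qquad\sigma(z_i)-\sigma(\chi(z_i)),\qquad-\sigma(\chi(z_i)).
\end{equation*}
In the last case it is a non-zero homogeneous element of $k[\epsilon^{\pm1},y]$.
It remains non-zero at $y=1$, so the support is empty.
In the other cases $\sigma(z_i)(x)$ is independent of $x$, and so are the $\Phi_{j,i,l}(x)$ by Lemma \ref{lemm:cas}.
\end{proof}

\subsection{Computation of the cycle} \label{ssec:cycle}

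For a module $W=k[\Xc]^r/I$, let $W^+$ (resp. $W^-$) be the quotient of $k[\Xc]^r$ by the homogeneous parts of highest (resp. lowest) weight of the elements of $I$.
Each is the special fibre of a flat family over $\Ab^1$ whose restriction to $\Gm$ is formed by the translates of $W$.
So if $W$ has dimension at most $\delta$, the $\delta$-dimensional cycle $[W^\pm]$ depends only on $[W]$, and does so additively (cf. \cite[Lemma A.2.7]{Ful}).
We need two cases, for $k$ algebraically closed.
\begin{enumerate}
\item[(a)] If $W$ is supported on $Y$, then $[W^\pm]=[W]$, because the components of $Y$ are $\Gm$-stable.
\item[(b)] If $W$ is supported on an integral fibre $\Phi^{-1}(a)$, then $[W^+]=c\,[Y]$ for some integer $c\geq0$.
Indeed $[W]=c\,[\Phi^{-1}(a)]$, and the highest parts of the equations $\Phi=a$ form the regular sequence which defines $Y$.
\end{enumerate}

\begin{lemm} \label{lemm:wall}
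Assume $R=\Oc\ps{y}$.
For $\kappa>0$ and all small $\eta>0$, we have $W_{\kappa\pm\eta}=W_\kappa^\pm$.
\end{lemm}

\begin{proof}
The relations of $W_\kappa$ are the sums of elements $f_{|y=1}$ with $f\in\gr_\kappa\bar N$ homogeneous.
Elements $f$ whose weights are congruent modulo $\kappa\Z$ can be combined into one after multiplication by powers of $y$.
For incongruent weights, the $f_{|y=1}$ have no weight in common.
So the highest (resp. lowest) part of a relation is that of a single $f_{|y=1}$, namely $(\ini_+f)_{|y=1}$ (resp. $(\ini_-f)_{|y=1}$).
We conclude by Lemma \ref{lemm:var} (2).
\end{proof}

\begin{defi} \label{defi:patched}
Assume $E/\Qp$ finite.
A \emph{patched module} over $R$ is a finitely generated $R\ps{H}$-module $M\neq0$ with an infinitesimal character and with the following property.
There is a power series ring $S$ over $\Oc$ with $\dim R=\dim S+\delta'$, such that the action extends to $(R\widehat\otimes_\Oc S)\ps{H}$ and $M$ is finite free over $S\ps{H}$.
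\end{defi}

\begin{lemm} \label{lemm:flat}
A patched module $M$ is topologically free over $R$, and $M/\mf_RM$ has dimension $\delta$.
\end{lemm}

\begin{proof}
We use three results of \cite[Appendix A]{GN}.
First, the depth and the dimension of $M$ are the same over $R\ps{H}$ and over $S\ps{H}$.
So $M$ is Cohen--Macaulay of dimension $\dim S+dn^2=\dim R+\delta$.
Second, $\dim M/\mf_RM\geq\dim M-\dim R$.
Third, a Cohen--Macaulay module for which equality holds is flat over $R$ (\cite[Proposition A.30]{GN}).
Equality does hold, by Propositions \ref{prop:incl} and \ref{prop:dim}.
Finally, a flat compact $R$-module is a product of copies of $R$.
\end{proof}

\begin{theo} \label{theo:local}
If $M$ is a patched module over $R$, then $\CC(M/\mf_RM)=c\,[Y]$ for some integer $c\geq1$.
\end{theo}

\begin{proof}
By a completed base change we may assume $k$ algebraically closed.
The conclusions of Lemma \ref{lemm:flat} are preserved.
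Put $M_0\coloneqq M/\mf_RM$.
Let $\Delta$ be as in Proposition \ref{prop:gen}, and let $D\subset\Xc$ be the hypersurface $\Delta\circ\Phi=0$.
It contains $Y$.

\emph{First, we restrict $M$ to a curve.}
The module $M/\mf_SM$ is finite free and non-zero over $\Lambda$, so its characteristic variety is $\Xc$.
Its reduction modulo $\mf_R$ is a quotient of $M_0$, with characteristic variety in $Y$.
Proposition \ref{prop:curve} provides a finite map $R/\varpi\to k\ps{y}$ such that
\begin{equation} \label{good}
\Char(\Omega)\not\subseteq D,\qquad\text{where }\Omega\coloneqq(M/\mf_SM)\otimes_Rk\ps{y}.
\end{equation}
Lift it to $R\to\Oc\ps{y}$, sending the $y_i$ into $y\Oc\ps{y}$.
The module $M\otimes_R\Oc\ps{y}$ is topologically free over $\Oc\ps{y}$ and has an infinitesimal character.
We apply §~\ref{ssec:supp} to it.
Thus $\bar M=M\otimes_Rk\ps{y}$ has no $y$-torsion, $\bar M/y=M_0$, and $\Omega$ is a quotient of $\bar M$.

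\emph{Second, we let $\kappa$ vary.}
Let $U$ be the set of $\kappa>0$ such that $\gr_\kappa\bar M$ is supported on $\Ab^1\times Y$.
It is open by Lemma \ref{lemm:var} (2), and the cycle $[W_\kappa]$ is locally constant on $U$ by Lemma \ref{lemm:wall} and (a).
For large $\kappa$, Lemma \ref{lemm:tf} gives $\gr_\kappa\bar M=(\gr M_0)[y]$.
So $\kappa\in U$ and $[W_\kappa]=\CC(M_0)$.

On the other hand, $\Omega$ is finitely generated over $\Lambda$, so $y^i\Omega\subseteq\mf_\Lambda\Omega$ for some $i$.
If $i\kappa<w_0$, then $y^i$ kills $\gr_\kappa\Omega$.
This module is then finitely generated over $k[\Xc]$, with support $\Char(\Omega)$.
As it is a quotient of $\gr_\kappa\bar M$, \eqref{good} shows that $\kappa\notin U$.

Hence the complement of $U$ has a largest element $\kappa_0$.
We have $[W_\kappa]=\CC(M_0)$ for all $\kappa>\kappa_0$, so by Lemma \ref{lemm:wall}
\begin{equation} \label{limit}
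\CC(M_0)=\left[W_{\kappa_0}^+\right].
\end{equation}

\emph{Finally, we locate the support $\Sigma\subseteq\Ab^1\times\Xc$ of $\gr_{\kappa_0}\bar M$.}
By Lemma \ref{lemm:var} (2), the modules $\gr_{\kappa_0}\bar M$ and $\gr_{\kappa_0+\eta}\bar M$ agree modulo $y$.
So the points of $\Sigma$ with $y=0$ lie over $Y$.
By Proposition \ref{prop:fibre}, the points with $y=1$ lie over a single fibre $\Phi^{-1}(a)$.
By homogeneity, every point $(y,x)\in\Sigma$ with $y\neq0$ satisfies $\Phi(x)\in\Gm\cdot a$.
Since $\kappa_0\notin U$, we have $a\neq0$.

In particular $x=0$ implies $y=0$ on $\Sigma$.
By the graded Nakayama lemma, $\gr_{\kappa_0}\bar M$ is finitely generated over $k[\Xc]$.
So $\bar M$ is finitely generated over $\Lambda$, and $\Char(\bar M)$ is the projection of $\Sigma$.
Therefore
\begin{equation*}
\Char(\Omega)\subseteq\Char(\bar M)\subseteq Y\cup\Phi^{-1}(\Gm\cdot a).
\end{equation*}
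By \eqref{good} we have $\Delta(a)\neq0$, so $\Phi^{-1}(a)$ is integral.
Now \eqref{limit} and (b) give $\CC(M_0)=c\,[Y]$, and $c\neq0$ because $M_0$ has dimension $\delta$.
\end{proof}

\section{Application to Hecke eigenspaces}

In §~\ref{ssec:global}, we apply Theorem \ref{theo:local} to automorphic forms.
In §~\ref{ssec:ind}, we compare the result with the characteristic cycles of parabolically induced representations.

\subsection{The global theorem} \label{ssec:global}

Assume $p\nmid2n$ and $E/\Qp$ finite and large enough.
Let $\rhob$ be a continuous $n$-dimensional representation over $k$ of the absolute Galois group of $F$, with $\Hom(\rhob,\rhob(1))=0$.
By local duality, its framed deformation ring $R^\square$ is a power series ring over $\Oc$.

We recall the output of \cite[§~2]{CEGGPS}.
After globalising $\rhob$ to a definite unitary group, one obtains a ring $R_\infty=R^\square\widehat\otimes_\Oc R'$, where $R'$ is a power series ring over a completed tensor product of $\Oc$-flat deformation rings at other places.
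One also obtains a power series ring $S_\infty$ over $\Oc$ with a map to $R_\infty$, such that $\dim R_\infty=\dim S_\infty+\delta'$, and a non-zero $R_\infty[G]$-module $M_\infty$ which is finite projective over $S_\infty\ps{\GL_n(\Oc_F)}$.
The representation
\begin{equation*}
\pi\coloneqq(M_\infty/\mf_{R_\infty}M_\infty)^\vee
\end{equation*}
is the Hecke eigenspace of the globalisation in a space of mod $p$ automorphic forms of infinite level at the chosen place.

\begin{theo} \label{theo:global}
We have $\Char(\pi)=Y$ as sets.
If $R_\infty$ is formally smooth over $\Oc$, then $\CC(\pi)=c\,[Y]$ for some integer $c\geq1$.
\end{theo}

\begin{proof}
Choose a power series ring $R''\subseteq R'$ over $\Oc$ over which $R'$ is finite, with $R''=R'$ in the smooth case.
Put $R\coloneqq R^\square\widehat\otimes_\Oc R''$.
By \cite[Theorem 9.27 and its proof]{DPS} (see also §~1.3 there), $\mathrm Z(\gf)$ acts on
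\begin{equation*}
\left(R_\infty^{\mathrm{rig}}\widehat\otimes_ED(H,E)\right)\otimes_{R_\infty\ps{H}}M_\infty
\end{equation*}
through a character with values in $(R^\square)^{\mathrm{rig}}$, built from the Sen operator of the universal lifting.
Since $R_\infty$ is finite over $R$, this module is unchanged when $R_\infty$ is replaced by $R$.
So $M_\infty$ is a patched module over $R$ in the sense of Definition \ref{defi:patched}, with $S=S_\infty$.
Theorem \ref{theo:local} gives $\CC(M_\infty/\mf_RM_\infty)=c\,[Y]$, which proves the second assertion.

In general $M_\infty/\mf_RM_\infty$ surjects onto $\pi^\vee$, and it has a finite filtration whose graded pieces are quotients of $\pi^\vee$.
So the two modules have the same characteristic variety.
It is contained in $Y$ by Proposition \ref{prop:incl}, and it contains every component of $Y$ since $c\geq1$.
\end{proof}

\subsection{Comparison with parabolically induced representations} \label{ssec:ind}

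For $0\leq a\leq e$, put $H_a\coloneqq1+p^m\varpi_F^a\Mn(\Oc_F)$.
By descending induction on $a$, we have $g-1\in\Fil^{w_a}\Lambda$ for all $g\in H_a$.
Hence conjugation by $\GL_n(\Oc_F)$ preserves the filtration of $\Lambda$.
The resulting action on $\Xc$ factors through $\GL_n(k_F)$, and conjugates each $x_j$ by matrices with entries in $\tau(k_F)$.
We call a subspace of $\bar k^n$ \emph{rational} if it is defined over $\tau(k_F)$.

\begin{lemm} \label{lemm:ind}
\begin{enumerate}
\item Let $P=LN$ be a proper standard parabolic subgroup and $V$ be an admissible smooth representation of $L$ over $k$.
If $x\in\Char(\Ind_{P^-}^GV)$, then each $x_j$ stabilises a proper non-zero rational subspace.
\item Assume $F$ unramified and $p>2$.
For a smooth character $\psi$ of the diagonal torus, $\CC(\Ind_{B^-}^G\psi)$ is the sum of the distinct $\GL_n(k_F)$-conjugates of $[\nf]$.
\end{enumerate}
\end{lemm}

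\begin{proof}
By the Iwasawa decomposition, the dual of $\Ind_{P^-}^GV$ is a direct sum, indexed by $P^-\backslash G/H$, of $\GL_n(\Oc_F)$-conjugates of the $\Lambda$-module
\begin{equation*}
\Lambda\otimes_{k\ps{P^-\cap H}}V^\vee.
\end{equation*}
This is generated by elements killed by the $b_{u,a}^{\alpha\gamma}$ with $E_{\alpha\gamma}\in\Lie N^-$.
So the corresponding entries of the $x_j$ vanish on its characteristic variety, which proves (1).

In case (2), the graded module of this summand is a quotient of $k[\nf]$.
By the Iwahori decomposition, the monomials in the $b_{u,a}^{\alpha\gamma}$ with $\alpha<\gamma$ form a topological basis.
So the graded module is $k[\nf]$ by Lemma \ref{lemm:basis}.
Finally $B^-\backslash G/H$ is the set of flags over $k_F$, and distinct flags give distinct conjugates of $\nf$.
\end{proof}

For an admissible representation $V$ of Gelfand--Kirillov dimension at most $\delta$, we let $\mu(V)$ be the coefficient of $[\nf]$ in $\CC(V)$.

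\begin{theo} \label{theo:BH}
Assume $F$ unramified and $R_\infty$ formally smooth, and let $c$ be as in Theorem \ref{theo:global}.
\begin{enumerate}
\item We have $\mu(\Ind_{B^-}^G\psi)=1$ for all $\psi$, and $\mu(\pi)=c\cdot\dim L^\otimes$.
\item As $\nu\to\infty$, we have
\begin{equation*}
\dim_k\pi[\mf_\Lambda^\nu]\sim c\prod_{0\leq l<i\leq n}\bigl(i+(p-1)l\bigr)^d\cdot\frac{\nu^\delta}{\delta!}.
\end{equation*}
\end{enumerate}
\end{theo}

\begin{proof}
Part (1) combines Lemma \ref{lemm:ind} (2), Theorem \ref{theo:global} and Proposition \ref{prop:mult}.
For (2), the multiplicity of $\gr\pi^\vee$ is $c$ times the degree of the complete intersection $Y$, and $\Phi_{j,i,l}$ has degree $i+(p-1)l$.
\end{proof}

For $\GL_2(\Qp)$, the scheme $Y$ has degree $2(p+1)$, and its cycle consists of the $p+1$ conjugates of $\nf$, each counted twice.
This is the cycle of an extension between two principal series.
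For every other group, $Y$ has components which parabolic induction does not reach.

\begin{coro} \label{coro:ss}
Assume $G\neq\GL_2(\Qp)$.
Then $\pi$ has no finite filtration whose graded pieces are subquotients of admissible representations induced from proper parabolic subgroups.
If $\bar k\otimes_k\pi$ has finite length, then it has a supersingular constituent of Gelfand--Kirillov dimension $\delta$.
\end{coro}

\begin{proof}
We first find $x\in Y$ such that $x_0$ stabilises no proper non-zero rational subspace.
If $d\geq2$, take $x_j=0$ for $j\neq0$, and take for $x_0$ a regular nilpotent matrix such that no proper non-zero step of its stable flag is rational.

Assume $d=1$ and $n\geq3$.
Let $v$ be a column vector whose entries are independent over $\Fp$.
Then $v,v^{(p)},v^{(p^2)}$ are linearly independent (Moore's determinant).
So the plane spanned by $v$ and $v^{(p)}$ contains no non-zero rational vector.
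Hence a general row vector $\ell$ with $\ell v=\ell v^{(p)}=0$ kills no non-zero rational vector.
Put $x_0\coloneqq v\ell$.
We have $x_0^2=(x'_0)^2=x_0x'_0=0$, so the pencil is nilpotent and $x_0\in Y$.
A subspace stable under $x_0$ either contains $v$ or is killed by $\ell$.
Neither is possible for a proper non-zero rational subspace.

By Theorem \ref{theo:global}, a component of $Y$ through this point lies in $\Char(\pi)$.
For any finite filtration of $\pi$ or of $\bar k\otimes_k\pi$, it therefore lies in the characteristic variety of some graded piece.
This piece has dimension $\delta$, and by Lemma \ref{lemm:ind} (1) it is not a subquotient of an admissible representation induced from a proper parabolic subgroup.
If it is irreducible over $\bar k$, it is supercuspidal, hence supersingular by \cite[Theorem 5]{AHHV}.
\end{proof}

\end{document}
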